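\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{\bf Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title[Willmore two-spheres up to deformation]{\bf Willmore two-spheres in spheres: the classification up to deformation}
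\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Abstract}\end{center}

We determine the connected components of the space of Willmore immersions $S^2\to S^n$ for every $n\ge3$. Two such immersions can be joined through Willmore immersions if and only if they have the same energy and are regularly homotopic, and we list the cases which occur. For $n\geq5$ we prove more generally that every compact Willmore surface of finite uniton type deforms to a plane algebraic curve; the proof uses the affine Grassmannian as a twistor space. For $n=3,4$ we show that the spaces of unbranched rational null curves in the quadric are irreducible once their degrees are fixed, and we count these curves by tensor invariants of $\mathfrak{so}_5$ and $\mathfrak{sl}_4$.\\

{\bf Keywords:} Willmore two-spheres; moduli spaces; finite uniton type; affine Grassmannian; null curves; Gaudin model.\\

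MSC(2020): 53A31; 53C43; 58E20; 53A10; 14M15

\section{Introduction}

An immersed closed surface $y:M\to S^n$ is a Willmore surface if it is critical for the conformally invariant energy
\[W(y)=\int_M(|H|^2+1)\,\dd M .\]
In genus zero one hopes to understand the whole critical set of this functional.

Bryant \cite{Br1} proved that the Willmore two-spheres in $S^3$ are the compactified Euclidean minimal spheres with embedded planar ends. In $S^4$ one has to add the twistor projections of rational curves in $\CP^3$ \cite{Ej,Mu,Mo}. In higher codimension there are Willmore two-spheres without a dual surface \cite{DW}. Wang \cite{W2} sorted all Willmore two-spheres into types according to their normalized potentials, and the number of types grows with $n$. Geometric descriptions by twistor curves and adjoint transforms were found by Ma, Wang and Wang \cite{MWW} in $S^5$ and by Ma, Pedit and Wang \cite{MPW} in general.

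These theorems describe one surface at a time. They leave open which Willmore two-spheres can be deformed into each other. For harmonic two-spheres in spheres the corresponding question was settled by Loo, Verdier, Kotani, and Guest and Ohnita (see \cite{Loo,Ko,GO}). For Willmore two-spheres it has, to our knowledge, remained open even in $S^3$. There the energy is $4\pi d$, where $d$ is the number of ends. Bryant \cite{Br2,Br3} described the cases $d=4,6$ and excluded $d=2,3,5,7$. All other values occur \cite{PX,He}, and Kusner and Schmitt \cite{KS} found the dimension of the moduli space for even $d\le14$.\\

In this paper we answer the question for all $n$ and all energies. \emph{Two Willmore two-spheres in $S^n$ can be joined through Willmore immersions if and only if they have the same energy and are regularly homotopic.} Thus every critical level is connected when $n\neq4$, while in $S^4$ the only further invariant is the normal Euler number. Theorem \ref{thm-main} gives the complete list of components.

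There are three difficulties. The first is to treat all types of potentials at once. We do this by lifting a Willmore surface to a holomorphic curve in an affine Grassmannian. The second is that the M\"obius group is not compact, so a deformation of the holomorphic data may leave the open Iwasawa cells or create branch points. We show that this happens only in real codimension four, so that a path of surfaces can avoid it. For $n\ge5$ we can then flow the curve into $\CP^3$. The third difficulty is that for $n=3,4$ there is no room for this flow. Here we relate null curves to eigenvectors of Gaudin Hamiltonians and prove that the monodromy of these eigenvectors is transitive.

Several ideas come from earlier work. Our lift refines the Grassmannian model of Uhlenbeck and Segal \cite{Uh,Se} (see also \cite{BG}) by means of the isotropy property of conformal Gauss maps used in \cite{DW,W2}. Deforming harmonic maps by flows of a complex group is the method of Guest and Ohnita \cite{GO}. The dictionary between spaces of polynomials and the Gaudin model is due to Mukhin, Tarasov, Varchenko, Rybnikov and Lu \cite{MTV,Ry,LMV}. Computing monodromy on degenerate configurations goes back to Eisenbud and Harris \cite{EH2}; see \cite{HKRW} for the real monodromy of the Gaudin model.\\

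The paper is organized as follows. Section 2 collects the background. Section 3 contains the main results and their consequences. Section 4 develops the twistor construction and treats $n\geq5$. Section 5 deals with null curves in quadrics and finishes the proof of the main theorem.

\section{Review of Willmore surfaces}

Throughout, $n\ge3$, $N=n+2$, and $M$ is a connected Riemann surface. We refer to \cite{BPP,DW} for details.

\subsection{The conformal Gauss map}
Regard $S^n$ as the projectivized light cone of $\R^N_1$. We extend the Lorentz product $\langle\,,\rangle$ complex bilinearly, and we complexify real subspaces without changing notation. A conformal immersion $y:M\to S^n$ has a local lift $Y$ to the light cone with $\langle Y_z,Y_{\bar z}\rangle=\frac12$. Its conformal Gauss map is the Lorentzian bundle $V=\mathrm{Span}\{Y,Y_z,Y_{\bar z},Y_{z\bar z}\}$, and $V^\perp$ is isomorphic to the normal bundle. Write
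\[\dd=D+\alpha\,\dd z+\bar\alpha\,\dd\bar z,\]
where the connection $D$ preserves $V$ and $V^\perp$, and $\alpha$ interchanges them. The Schwarzian $s$ and the Hopf differential $\kappa\in V^\perp$ satisfy
\begin{equation}\label{eq-str}
Y_{zz}=-\tfrac s2Y+\kappa,\qquad
\alpha\psi=2\langle\psi,D_{\bar z}\kappa\rangle Y-2\langle\psi,\kappa\rangle Y_{\bar z}\quad(\psi\in V^\perp).
\end{equation}
The Codazzi equation says that $D_{\bar z}D_{\bar z}\kappa+\frac{\bar s}2\kappa$ is real. The surface is Willmore if and only if this vector vanishes, or equivalently $V$ is harmonic: $\alpha_{\bar z}=[\bar\alpha,\alpha]$.

\subsection{Extended solutions}
Let $y$ be Willmore, fix $z_0\in M$ and put $V_0=V(z_0)$. For $\lambda\in\C^*$ the system
\begin{equation}\label{eq-ext}
\dd\Phi=\Phi\big((\lambda^{-1}-1)\alpha\,\dd z+(\lambda-1)\bar\alpha\,\dd\bar z\big),\qquad\Phi(z_0)=I,
\end{equation}
has a solution $\Phi=\Phi_\lambda$ on the universal cover. It is orthogonal, it is real for $|\lambda|=1$, and $\Phi_1=I$. Moreover $\Phi_{-\lambda}=\rho_0\Phi_\lambda\rho$, where $\rho$ is $1$ on $V$ and $-1$ on $V^\perp$, and $\rho_0=\rho(z_0)$. We say that $y$ is of \emph{finite uniton type} if $\Phi$ is single valued on $M$ and is a Laurent polynomial in $\lambda$.

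For compact $M$ the first condition implies the second, by Uhlenbeck's argument \cite{Uh}. Indeed $\Phi_{z\bar z}+\Phi_{\bar z}\alpha+\Phi_z\bar\alpha=0$, so all $\Phi_\lambda$ lie in one finite dimensional space. On that space \eqref{eq-ext} is a uniquely solvable linear system with coefficients in $\C[\lambda^{\pm1}]$. Hence $\Phi$ is rational in $\lambda$, and it has no poles in $\C^*$. In particular all Willmore two-spheres are of finite uniton type.

\subsection{Minimal surfaces and twistor surfaces}\label{sec-classical}
Let $Q^n$ be the quadric of complex null lines. A holomorphic curve in $Q^n$ is \emph{null} if its tangent lines lie in $Q^n$. Choose real null vectors $p_0,p_\infty$ with $\langle p_0,p_\infty\rangle=-1$, and embed $\C^n$ in $Q^n$ by $f\mapsto[p_0+f+\frac12\langle f,f\rangle p_\infty]$. The real part $\C^n\to\R^n$ extends to the smooth map
\[\mathrm{Re}:Q^n\setminus\{[p_\infty]\}\to S^n,\quad [F]\mapsto\big[\langle F,\bar F\rangle p_\infty-2\langle F,p_\infty\rangle\bar F-2\langle\bar F,p_\infty\rangle F\big].\]
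Let $\gamma:\CP^1\to Q^n$ be an unbranched null curve of degree $d$ which is transverse to the hyperplane $p_\infty^\perp$. Then $\gamma$ misses $[p_\infty]$, and $\mathrm{Re}\,\gamma$ is a Willmore immersion of energy $4\pi d$. It compactifies a complete minimal sphere in $\R^n$ with $d$ embedded planar ends, and all such minimal spheres arise in this way \cite{Br1,Br2}.

The maximal isotropic subspaces $E\subset\C\otimes\R^6_1$ form two copies $Z^\pm$ of $\CP^3$, which a reflection of $S^4$ interchanges. The map $E\mapsto E\cap\bar E$ is the twistor fibration $Z^\pm\to S^4$. The derivative of a holomorphic immersion $E:M\to Z^\pm$ is a nonzero skew form on $E$, so its kernel is a line $E_1\subset E$. The curve is tangent to a fibre exactly where $E_1$ is real. If this happens nowhere, its projection is a Willmore immersion, called a \emph{twistor surface}.

A plane in $Z^\pm$ contains exactly one fibre. The projection identifies the rest of the plane with $\R^4=\C^2$, for some orthogonal complex structure. For compact $M$, an immersion $M\to\CP^2$ of degree $d$ which is transverse to the line at infinity therefore gives a twistor surface. It is also minimal with $d$ embedded planar ends, so its energy is $4\pi d$. We call it a \emph{compactified plane curve}.

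\begin{theorem}[\cite{Br1,Ej,Mu,Mo}]\label{thm-old}
Let $y:\CP^1\to S^n$ be a conformal Willmore immersion, $n=3$ or $4$. Then either $y=\mathrm{Re}\,\gamma$ as above after a rotation of $S^n$, or $n=4$ and $y$ is a twistor surface.
\end{theorem}

\section{Classification of Willmore two-spheres up to deformation}

Two Willmore immersions of a closed surface are \emph{Willmore homotopic} if they are joined by a smooth path of Willmore immersions. Since such a path consists of critical points, $W$ is constant along it. By Smale's theorem \cite{Sm}, any two immersions $S^2\to S^n$ are regularly homotopic if $n\ne4$, and for $n=4$ the regular homotopy class is determined by the normal Euler number $e$.

\subsection{The general case}

\begin{theorem}\label{thm-main}
Two Willmore immersions $S^2\to S^n$ are Willmore homotopic if and only if they have the same energy and are regularly homotopic. The complete list of classes is as follows.
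\begin{enumerate}
\item For $n=3$: one class with $W=4\pi d$ for each positive integer $d\ne2,3,5,7$.
\item For $n=4$: one class with $W=4\pi d$ and $e=2k$ for each pair of integers $d\geq1$ and $k$ such that
\[|k|=d-1\qquad\text{or}\qquad 2|k|\le d-4.\]
\item For $n\ge5$: one class with $W=4\pi d$ for each positive integer $d$. It contains the compactified rational plane curves of degree $d$.
\end{enumerate}
\end{theorem}

We deduce this from Theorems \ref{thm-uniton} and \ref{thm-null} in Section \ref{sec-end}.

\begin{remark}\
\begin{enumerate}
\item Both $W$ and $e$ are continuous and take discrete values. Hence these classes are the connected components of the space of Willmore immersions in the $C^\infty$ topology. In $S^4$ the level $4\pi d$ has one component for $d=1$, two for $d=2,3$, and $2\lfloor d/2\rfloor-1$ for $d\geq4$.
\item For $n\ge5$, neither the type of the potential \cite{W2}, nor the isotropy order \cite{MPW}, nor the existence of a dual surface obstructs a deformation. The values of $W$ in (3) are those predicted in \cite{MWW}.
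\end{enumerate}
\end{remark}

\subsection{Surfaces of finite uniton type}
In codimension at least three the genus plays no role in our argument.

\begin{theorem}\label{thm-uniton}
Let $M$ be a compact Riemann surface and $n\ge5$. Every conformal Willmore immersion $M\to S^n$ of finite uniton type can be deformed, through such immersions, to a compactified plane curve.
\end{theorem}

\begin{corollary}
A compact Riemann surface admits a conformal Willmore immersion of finite uniton type and energy $4\pi d$ into some sphere if and only if it admits a holomorphic immersion of degree $d$ into $\CP^2$. For a general Riemann surface of genus $g\ge1$, every such Willmore immersion has $W\ge8\pi(1+g/3)$.
\end{corollary}

\begin{proof}
We may assume $n\geq5$ and apply Theorem \ref{thm-uniton}. Conversely, compactified plane curves are of finite uniton type by Proposition \ref{prop-proj} and \eqref{eq-model}. If $g\ge1$, the plane curve does not lie in a line, and the Brill--Noether theorem \cite{GH} gives $g\ge3(g-d+2)$.
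\end{proof}

\subsection{Willmore two-spheres in $S^3$ and $S^4$}\label{sec-34}
We use the Klein correspondence as in \cite{Br2,Br3}. Identify $Q^4$ with the Grassmannian of $2$-planes in $\C^4$, and $Q^3$ with the set of Lagrangian planes of a symplectic form. Let $G$ be $SL(4,\C)$ or $Sp(4,\C)$ accordingly.

An unbranched null curve is a subbundle $F_2\subset\CP^1\times\C^4$ whose derivative $F_2\to\C^4/F_2$ has rank one everywhere. Let $F_1$ be the kernel and $F_3/F_2$ the image, and put $d_i=-\deg F_i$ and $d=d_2$. The derivative is an isomorphism $F_2/F_1\to T^*\CP^1\otimes F_3/F_2$. Therefore
\[d_1=d-1+k,\qquad d_3=d-1-k\]
for some integer $k$. If $n=3$, then $F_3=F_1^\perp$ and $k=0$.

If $F_1$ or $F_3$ is constant, then $|k|=d-1$ and the curve lies in a plane contained in $Q^4$; for $n=3$ it is a line. Otherwise $F_1$ is a full curve in $\CP^3$ with osculating flag $F_1\subset F_2\subset F_3$. The derivatives $F_1\to F_2/F_1$ and $F_3/F_2\to\C^4/F_3$ then vanish on divisors $R_1$ and $R_3$ of degrees
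\[r_1=d-4+2k\geq0,\qquad r_3=d-4-2k\geq0 .\]
For $n=3$ we have $R_1=R_3$. Denote the varieties of these non-planar unbranched null curves by $\cN^3_d$ and $\cN^4_{d,k}$, and put
\begin{equation}\label{eq-V}
\VV=\big((\C^5)^{\otimes(d-4)}\big)^{\mathfrak{so}_5}\ \ (n=3),\qquad
\VV=\big((\C^4)^{\otimes r_3}\otimes(\C^{4*})^{\otimes r_1}\big)^{\mathfrak{sl}_4}\ \ (n=4).
\end{equation}

\begin{theorem}\label{thm-null}
Let $d\ge4$ and $2|k|\le d-4$.
\begin{enumerate}
\item $\cN^3_d$ is empty for $d=5,7$. Otherwise it is irreducible of complex dimension $d+6$.
\item $\cN^4_{d,k}$ is irreducible of complex dimension $2d+7$.
\item In both cases the curves with given generic divisors $R_1,R_3$ form exactly $\dim\VV$ orbits of $G$.
\end{enumerate}
\end{theorem}

\begin{example}
For $n=3$ and $d=4,5,\dots,11$ the numbers in (3) are
\[1,\ 0,\ 1,\ 0,\ 3,\ 1,\ 15,\ 15.\]
Bryant's gaps at five and seven ends thus express the absence of $SO(5)$-invariant tensors of order one and three. The first odd case, nine ends, corresponds to the determinant on $\C^5$.

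For $d\geq4$, $d\neq5,7$, the minimal spheres in $\R^3$ with $d$ embedded planar ends form a connected family. Modulo reparametrizations and similarities its real dimension is $2(d+6)-3-6-7=2d-4$, where the $3$ accounts for imaginary translations. This agrees with \cite{KS} for even $d\le14$.
\end{example}

\section{The affine Grassmannian as a twistor space}

We first set up the twistor correspondence, then prove a general position lemma, and finally prove Theorem \ref{thm-uniton}.

\subsection{Lattices}
Fix a Lorentzian $4$-space $V_0\subset\R^N_1$. Put $\mu=\lambda^2$, $\cR=\C[\mu^{\pm1}]$ and
\[\cH=\bigoplus_{j\in\mathbb Z}\cH_j,\qquad \cH_j=\lambda^jV_0\ \ (j\text{ even}),\qquad\cH_j=\lambda^jV_0^\perp\ \ (j\text{ odd}).\]
This is a free $\cR$-module of rank $N$, and the pointwise product $\langle v,w\rangle$ takes values in $\cR$. Let $(v,w)$ be its constant term. For subspaces of $\cH$, the symbol $\perp$ refers to $(\,,)$. Conjugation is pointwise on $|\lambda|=1$, so $\bar\lambda=\lambda^{-1}$.

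A \emph{lattice} is a subspace $C\subset\cH$ with $\mu C\subset C$ and $\cH_{>l}\subset C\subset\cH_{\ge-l}$ for some $l$, called a bound for $C$. The conjugate of a lattice is an \emph{opposite lattice}. A lattice is determined by its intersection with the finite dimensional space $\cH_{[-l,l]}$. Smooth and holomorphic families of lattices are understood in this sense, with a common bound. If $C$ is a lattice, then so is $C^\perp$, and
\begin{equation}\label{eq-pos}
\langle C,C^\perp\rangle\subset\mu\,\C[\mu],\qquad\dim C/\mu C=N .
\end{equation}
If $B$ is an opposite lattice, linear algebra in $\cH_{[-l,l]}$ gives $(C\cap B)^\perp=C^\perp+B^\perp$. If $C$ and $B$ are isotropic, it also gives
\begin{equation}\label{eq-index}
\dim(C^\perp\cap B^\perp)=\dim(C\cap B)+\tfrac12\dim C^\perp/C+\tfrac12\dim B^\perp/B .
\end{equation}

We say that $C$, and likewise $\bar C$, has \emph{type $m$} if $\mu C^\perp\subset C\subset C^\perp$ and $\dim C^\perp/C=m$. In this case $C^\flat=\mu C^\perp$ has $(C^\flat)^\perp=\mu^{-1}C$ and is of type $2N-m$. For opposite lattices we put $B^\flat=\mu^{-1}B^\perp$. The lattices of type $0$ form the affine Grassmannian of the orthogonal group.

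For $0\neq v\in\cH$ let $\ell_v=\{w\in\cH: v\wedge w=0\}$, with the pointwise wedge product. Then $\ell_v=\cR v_0$ for some $v_0$ without zeros in $\C^*$, and each lattice meets $\ell_v$ in a space $\mu^j\C[\mu]v_0$. If $C$ has type $m$, then $\ell_v\cap C^\flat$ has codimension one in $\ell_v\cap C^\perp$. Hence one of the following holds:
\begin{equation}\label{eq-alt}
\begin{split}
\text{(I)}\quad&\ell_v\cap C=\ell_v\cap C^\perp;\\
\text{(II)}\quad&\ell_v\cap C=\ell_v\cap C^\flat,\text{ and this has codimension one in }\ell_v\cap(C^\flat)^\perp .
\end{split}
\end{equation}
The same alternative applies to opposite lattices.

\subsection{The twistor correspondence}

\begin{definition}
A \emph{lattice curve} on $M$ is a holomorphic family of lattices $A\subset L$, of types $4$ and $0$, such that
\begin{enumerate}
\item[(i)] $\partial_zA\subset L$, and hence $\partial_zL\subset A^\perp$;
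\item[(ii)] $\partial_z:L/A\to A^\perp/L$ is an isomorphism at every point;
\item[(iii)] $\partial_zA^\perp\subset\mu^{-1}A$.
\end{enumerate}
It is \emph{regular} if $A\cap\bar A=0$ at every point.
\end{definition}

\begin{proposition}\label{prop-proj}
For a regular lattice curve, $L\cap\bar L$ is a line spanned by a real null loop $Y$, and $y=[Y|_{\lambda=1}]$ is a conformal Willmore immersion of finite uniton type. Every such immersion with $V(z_0)=V_0$ is obtained in this way.
\end{proposition}

We call $y$ the \emph{projection} of the curve. Since $L\cap\bar L$ has constant dimension, $y$ depends smoothly on parameters.

\begin{proof}
Put $\cV=A^\perp\cap\bar A^\perp$ and $\cU=\mu^{-1}A\cap\bar A$. Both $\cV$ and $\lambda\,\cU$ are invariant under conjugation, and $\dim\cV=4$ by \eqref{eq-index}. From \eqref{eq-pos} and its conjugate we get
\begin{equation}\label{eq-const}
\langle\cV,\cV\rangle\subset\C,\qquad\langle\cV,\cU\rangle=0,\qquad\langle\lambda\,\cU,\lambda\,\cU\rangle\subset\C .
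\end{equation}
We will use the following fact twice.
\begin{itemize}
\item[$(*)$] A real element of $\lambda\cH$ cannot be a nonzero null or timelike vector for all $\lambda\in S^1$.
\end{itemize}
Indeed, its product with a timelike vector of $V_0$ is a real odd function of $\lambda$, and so has a zero.

\emph{Step 1: $A\cap\cV=0$.} Suppose that $0\neq v\in A\cap\cV$. Then $\langle v,v\rangle=\langle v,\bar v\rangle=0$ by \eqref{eq-const}. Orthogonal real null vectors are proportional, so $v\wedge\bar v=0$, and $\ell_v=\cR v_0$ is invariant under conjugation. After scaling, $\bar v_0=\mu^jv_0$ for some $j$. Then $\lambda^jv_0$ is real, null and nowhere zero, so $j$ is even by $(*)$. Thus we may take $v_0$ real.

Since $A\cap\bar A=0$, we now have $\ell_v\cap A\subset\mu\C[\mu]v_0$. Hence $\ell_v\cap A^\perp\subset\C[\mu]v_0$, and so $\ell_v\cap\bar A^\perp\subset\C[\mu^{-1}]v_0$. This contradicts $0\neq v\in A\cap\bar A^\perp$.

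\emph{Step 2: $\cV$ is Lorentzian.} By Step 1, $A^\perp=A\oplus\cV$. So $\cV$ is nondegenerate, and $\cH=A^\perp+\bar A^\perp=A\oplus\cV\oplus\bar A$. Consequently
\begin{equation}\label{eq-split}
\mu^{-1}A=A^\perp\oplus\cU,\qquad\mu^{-1}A\cap\bar A^\perp=\cV\oplus\cU,\qquad\dim\cU=N-4 .
\end{equation}
If $u\in\cU$ and $\langle u,\cU\rangle=0$, then $u$ is orthogonal to $\mu A^\perp\oplus\mu\,\cU=A$, so $u=0$. Thus $\lambda\,\cU$ is nondegenerate, and it is positive definite by $(*)$. By \eqref{eq-const}, evaluation at any $\lambda\in S^1$ is an isometry of $\cV\oplus\lambda\,\cU$ onto $\C\otimes\R^N_1$. Hence $\cV$ is Lorentzian.

\emph{Step 3: the surface.} The isotropic plane $\cP=L\cap\cV$ of the Lorentzian $4$-space $\cV$ meets $\bar\cP$ in a line. This line is $L\cap\bar L$. Let $Y$ be a real local section without zeros. The operator $\partial_z$ preserves $\bar A$, $\bar L$ and $\bar A^\perp$. Hence $Y_z\in A^\perp\cap\bar L=\bar\cP$ and $Y_{z\bar z}\in\cV$. As $Y\notin A$, condition (ii) gives $Y_z\notin L$, so $Y,Y_z$ is a basis of $\bar\cP$. Therefore $[Y(\lambda)]$ is a conformal immersion with conformal Gauss map $\cV(\lambda)$, for each $\lambda\in S^1$. We normalize $\langle Y_z,Y_{\bar z}\rangle=\frac12$.

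By (iii), the conjugate of (i), and \eqref{eq-split},
\begin{equation}\label{eq-der}
\partial_z\cV\subset\cV\oplus\cU,\qquad\partial_{\bar z}\,\cU\subset\cV\oplus\cU .
\end{equation}
So $s$ is independent of $\lambda$, $\kappa$ is a section of $\cU$, and $D_{\bar z}$ preserves $\cU$. Thus $D_{\bar z}D_{\bar z}\kappa+\frac{\bar s}2\kappa$ lies in $\cU\subset\bar A$. It is real by the Codazzi equation, so it lies in $A\cap\bar A=0$, and $y$ is Willmore. (The Codazzi equation is used in the same way in \cite{W4} for isotropic surfaces in $S^6$.)

Define $\Psi_\lambda$ by $\Psi_\lambda(w(1))=w(\lambda)$ for $w\in\cV\oplus\lambda\,\cU$. By \eqref{eq-der} and its conjugate, $\Psi(z_0)^{-1}\Psi$ solves \eqref{eq-ext}. Hence $y$ is of finite uniton type.

\emph{Step 4: the lift.} Given $y$ and $\Phi$, put $P=\mathrm{Span}\{Y,Y_{\bar z}\}$ and
\[A=\Phi(\lambda V^\perp\oplus\lambda^2V\oplus\lambda^3V^\perp\oplus\cdots),\qquad L=\Phi P\oplus A .\]
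These are lattices in $\cH$ of types $4$ and $0$, with $A^\perp=\Phi V\oplus A$. Under $\Phi$, the operators $\partial_z$ and $\partial_{\bar z}$ correspond to $D_z+\lambda^{-1}\alpha$ and $D_{\bar z}+\lambda\bar\alpha$. By \eqref{eq-str} and the definition of $V$,
\[D_{\bar z}P\subset P,\qquad\alpha V^\perp\subset P,\qquad\alpha P=0,\]
and $D_z:P\to V/P$ is an isomorphism. So $A$ and $L$ are holomorphic and satisfy (i)--(iii). Since $\Phi$ is real, $A\cap\bar A=0$ and $L\cap\bar L=\C\,\Phi Y$. Finally $\Phi_1Y=Y$.
\end{proof}

\subsection{General position}
Let $\Gamma$ be the group of $\cR$-linear isometries of $\cH$. It acts on lattice curves, but it does not preserve regularity.

\begin{lemma}\label{lem-gp}
Let $C_x$ be a smooth family of lattices over a compact manifold $X$, possibly with boundary. In each of the following cases there is a smooth path $g_t\in\Gamma$, $0\le t\le1$, with $g_0=I$ and with the stated properties.
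\begin{enumerate}
\item[(a)] Suppose that the $C_x$ have type $4$ and $\dim X\le3$. Let $X_0\subset X$ be a closed set on which $C_x\cap\bar C_x=0$. Then $g_tC_x\cap\overline{g_tC_x}=0$ whenever $t=1$ or $x\in X_0$.
\item[(b)] Suppose that $N\ge7$, the $C_x$ have type $0$ and $\dim X\le5$. Let $B$ be an opposite lattice of type $6$. Then $g_1C_x\cap B=0$ for all $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the Lie algebra of $\cR$-linear skew endomorphisms of $\cH$. Its elements are matrix Laurent polynomials in $\lambda$. Let $K(T,T')$ be the constant term of $-\frac12\mathrm{tr}(TT')$. We regard $v\wedge w$ as the element $u\mapsto\langle v,u\rangle w-\langle w,u\rangle v$ of $\mathfrak g$, so that $K(T,v\wedge w)=(Tv,w)$.

Split $V_0=P_1\oplus P_2$ into isotropic planes. The space $P_1\oplus\lambda V_0^\perp\oplus\mu P_2$ generates $\cH$ freely, and the products of its elements lie in $\C\mu$. So $\mathfrak g\cong\mathfrak{so}(N,\C)\otimes\cR$, and $\mathfrak g$ is spanned by elements of square zero.

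Let $l$ be a bound for all $C_x$ and $C_x^\flat$, and in case (b) also for $\bar B$ and $\bar B^\flat$. Let $\mathfrak g'\subset\mathfrak g$ consist of the elements which involve only powers $\lambda^j$ with $|j|\le2l$. The form $K$ is nondegenerate on $\mathfrak g'$. Choose $T_1,\dots,T_m\in\mathfrak g$ of square zero whose span contains $\mathfrak g'$, and put
\[g(a)=(I+a_1T_1)\cdots(I+a_mT_m)\in\Gamma,\qquad a\in\C^m .\]
Write $C=g(a)C_x$, and in case (a) write $B=\bar C$. Call $(a,x)$ \emph{bad} if $C\cap B\neq0$. It suffices to find arbitrarily small $a$ such that no $(a,x)$ is bad. We can then take $g_t=g(ta)$, because the bad set is closed and $X_0$ is compact.

\emph{Step 1.} Put $c=4$ in case (a) and $c=3$ in case (b). Call $(C,B)$ the first pair. The second pair is $(C^\flat,B^\flat)$ in case (a) and $(C,B^\flat)$ in case (b). We claim that at a bad point one of the two pairs, say $(C_1,B_1)$, admits vectors
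\begin{equation}\label{eq-vw}
v\in C_1\cap B_1,\qquad w_1,\dots,w_c\in C_1^\perp\cap B_1^\perp,
\end{equation}
real in case (a), such that the $v\wedge w_j$ are linearly independent over $\C$.

Take $0\ne v\in C\cap B$, real in case (a), and apply \eqref{eq-alt} to $B$. In case (a) the same alternative holds for $C$, by conjugation. The kernel of $w\mapsto v\wedge w$ on $C_1^\perp\cap B_1^\perp$ is its intersection with $\ell_v$.

If (I) holds, take the first pair. The kernel then lies in $C\cap B$, so the rank is at least $c$ by \eqref{eq-index}. If (II) holds, take the second pair; then $v\in C_1\cap B_1$. The dimension of the kernel exceeds $\dim(C_1\cap B_1)$ by at most $2$ in case (a), and by at most $1$ in case (b). By \eqref{eq-index} the rank is at least
\[(2N-4)-2\ge4\quad\text{in case (a)},\qquad(N-3)-1\ge3\quad\text{in case (b)}.\]
In case (a) the space $C_1^\perp\cap B_1^\perp$ is spanned by real vectors. This proves the claim.

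\emph{Step 2.} To a tangent vector $\dot a$ at $a$ associate $T=\dot g(a)g(a)^{-1}\in\mathfrak g$. We claim that at all bad points with $a$ sufficiently small, the complex linear map
\[\dot a\mapsto\big((Tv,w_1),\dots,(Tv,w_c)\big)\in\C^c\]
is onto. Otherwise there is a sequence of bad points with $a\to0$, and there are nonzero elements $\xi=v\wedge w$ with $v,w\in C_1^\perp\cap B_1^\perp$ and $K(T,\xi)=0$ for all $\dot a$.

The element $g(a)^{-1}\xi g(a)$ contains no power of $\lambda$ below $-2l$. Likewise $\overline{g(a)}^{\,-1}\xi\,\overline{g(a)}$ in case (a), and $\xi$ itself in case (b), contain no power above $2l$. So the $\xi$ stay in a fixed finite dimensional space. After normalization a subsequence converges to a nonzero element of $\mathfrak g'$ which is $K$-orthogonal to $T_1,\dots,T_m$. This is impossible.

\emph{Step 3.} Divide the bad points with small $a$ into finitely many sets $\Sigma$, according to the pair chosen in Step 1 and to $\dim(C_1\cap B_1)$. Fix a point of $\Sigma$. After truncation, the difference map $C_1\oplus B_1\to\cH$ is a smooth family of linear maps between finite dimensional spaces. Its kernel is $C_1\cap B_1$, and its cokernel is dual to $C_1^\perp\cap B_1^\perp$.

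The rank of this map is constant on $\Sigma$. So near the fixed point the Schur complement of a maximal invertible block vanishes on $\Sigma$. The derivative of its $(v,w_j)$-entry in the direction $\dot a$ is
\[(Tv-\bar Tv,w_j)=2i\,\mathrm{Im}(Tv,w_j)\ \ \text{in case (a)},\qquad(Tv,w_j)\ \ \text{in case (b)}.\]
By Step 2, $\Sigma$ is locally contained in a submanifold of $\C^m\times X$ of real codimension $4$ in case (a) and $6$ in case (b). This codimension exceeds $\dim X$. Countably many such submanifolds cover $\Sigma$, so its projection to $\C^m$ has measure zero.
\end{proof}

\begin{corollary}\label{cor-path}
Let $M$ be compact. If two regular lattice curves are joined by a smooth path of lattice curves, then their projections are joined by a smooth path of conformal Willmore immersions of finite uniton type.
\end{corollary}

\begin{proof}
Let $\gamma_u$, $0\le u\le1$, be the path. Apply Lemma \ref{lem-gp}(a) to the lattices $A$, with $X=M\times[0,1]$ and $X_0=\partial X$. The three paths $g_t\gamma_0$, $g_1\gamma_u$ and $g_{1-t}\gamma_1$ consist of regular curves. Concatenate them, reparametrize smoothly and apply Proposition \ref{prop-proj}.
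\end{proof}

\subsection{Proof of Theorem \ref{thm-uniton}}
Assume at first only that $n\ge4$. Choose a nonzero null vector $\epsilon\in V_0^\perp$, and let $V_1$ be the orthogonal complement of $\epsilon,\bar\epsilon$ in $V_0^\perp$. Define a second grading of $\cH$ by
\[\cH^0=V_0\oplus\C\lambda\epsilon\oplus\C\lambda^{-1}\bar\epsilon,\qquad\cH^1=\lambda V_1,\qquad\cH^{j+2}=\mu\cH^j .\]
Then $\overline{\cH^j}=\cH^{-j}$, and $(\cH^i,\cH^j)=0$ unless $i+j=0$. Evaluation at $\lambda=1$ identifies $\cH^0$ with $\C\otimes\R^6_1$. A holomorphic immersion $E:M\to Z^\pm$ therefore defines a lattice curve
\begin{equation}\label{eq-model}
A=E_1\oplus\cH^{>0},\qquad L=E\oplus\cH^{>0}.
\end{equation}
It is regular exactly when $E$ is nowhere tangent to a fibre, and its projection is then the twistor surface of $E$.

Now let $n\ge5$, and let $(A,L)$ be the lift of the given immersion. By Corollary \ref{cor-path} it is enough to join $(A,L)$, through lattice curves, to the curve \eqref{eq-model} of a compactified plane curve.

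The opposite lattice $B=\cH^{<0}$ has type $6$. Let $X$ be the set of pairs $(z,L')$ with $z\in M$ and $A(z)\subset L'=L'^\perp$. Each such $L'$ is a lattice. The fibres of $X\to M$ consist of two projective lines, so $X$ is a compact $4$-manifold. By Lemma \ref{lem-gp}(b), after moving the curve along a path in $\Gamma$ we may assume that $L'\cap B=0$ on all of $X$. Every vector of $A^\perp\cap B$ is isotropic, hence lies in some $L'$. So
\[A^\perp\cap\cH^{<0}=0\quad\text{at every point of }M .\]

Let $C$ be one of $A$, $L$, $A^\perp$. Then $C\cap\cH^{<0}=0$, and taking orthogonal complements in $C^\perp\cap\cH^{<0}=0$ gives $C+\cH^{\le0}=\cH$. Hence $C\cap\cH^{\le0}$ projects isomorphically onto a holomorphic subbundle $C^0\subset\cH^0$. By \eqref{eq-index} the ranks of $A^0$, $L^0$ and $(A^\perp)^0$ are $1$, $3$ and $5$, and $L^0$ is isotropic. The resulting isomorphisms
\[L/A\cong L^0/A^0,\qquad A^\perp/L\cong(A^\perp)^0/L^0\]
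commute with $\partial_z$. By (i) and (ii), $E=L^0$ is an immersion into $Z^\pm$ with $E_1=A^0$.

For $0<t\le1$ let $\tau_t$ act on $\cH^j$ by $t^{-j}$. It preserves $(\,,)$ and satisfies $\tau_t\mu=t^{-2}\mu\tau_t$, so it maps lattice curves to lattice curves. Modulo $\cH^{>l}$, for large $l$, the bundle $C$ has local frames of the form
\[h+(\text{terms of lower degree}),\]
where $h$ runs through a frame of $C^0$ and bases of $\cH^1,\dots,\cH^l$. After rescaling, $\tau_t$ sends such a vector to $h+O(t)$, polynomially in $t$. So $\tau_tC$ extends smoothly to $t=0$, with value $C^0\oplus\cH^{>0}$. We have reached a curve of the form \eqref{eq-model}.

Finally, choose coordinates on $Z^\pm=\CP^3$ such that $[0:0:0:1]$ lies on no tangent line of $E$. The maps $\mathrm{diag}(1,1,1,t)$, $0\leq t\leq1$, deform $E$ through immersions into a plane. A path in $PGL(3,\C)$ then makes the curve transverse to the fibre contained in that plane. This proves Theorem \ref{thm-uniton}.\qed

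\section{Null curves in quadrics and the Gaudin model}

In Sections 5.1 and 5.2 we prove Theorem \ref{thm-null}. Let $\cN$ be $\cN^3_d$ or $\cN^4_{d,k}$, and let $r$ be the number of tensor factors in \eqref{eq-V}. The divisors $R_1,R_3$ vary in an irreducible variety of dimension $r$.

\subsection{Reduction to the Gaudin model}
The homogeneous coordinates of the curve $F_1$ span a $4$-dimensional space $\sigma(F_1)$ of polynomials of degree at most $d_1$. For $n=4$ the fibres of $\sigma$ are the $G$-orbits.

The space $\sigma(F_1)$ is called \emph{self-dual} if $F_3$ is the orthogonal complement of $F_1$ for some nondegenerate bilinear form $\omega$ on $\C^4$. Since $F_1$ is full, $\omega$ is unique up to scale. For a lift $f$ of $F_1$ we have $\omega(f^{(i)},f^{(j)})=0$ when $i+j\le2$, so the transpose of $\omega$ is a multiple of $\omega$. As $\omega(f,f''')=-\omega(f''',f)\not\equiv0$, the form is skew. So for $n=3$ we are dealing exactly with self-dual spaces, and again the fibres of $\sigma$ are the $G$-orbits.

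\begin{lemma}\label{lem-dim}
Every irreducible component of $\cN$ has dimension $r+\dim G$ and dominates the variety of divisors $R_1,R_3$.
\end{lemma}

\begin{proof}
View $(F_1,F_2,F_3)$ as a map into the flag manifold of $G$. The pulled back tangent bundle is filtered by line bundles indexed by the positive roots $\theta$. Their degrees $\delta_\theta$ are additive in $\theta$. For the simple roots, the numbers $\delta_\theta-2$ are $r_1,0$ if $n=3$ and $r_1,0,r_3$ if $n=4$.

All maps with these degrees form a smooth variety of dimension $\sum_\theta(\delta_\theta+1)$. The conditions $\partial F_i\subset F_{i+1}$ say that the derivative vanishes modulo the simple root directions. Since all $\delta_\theta\ge2$, they define the zero set of a section of a vector bundle of rank $\sum_{\theta\text{ not simple}}(\delta_\theta-1)$. The variety $\cN$ is open in this zero set. So each component has dimension at least
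\[\sum_{\theta\text{ simple}}(\delta_\theta+1)+2\,\#\{\theta\text{ not simple}\}=r+\dim G .\]
On the other hand, the Wronskian of $\sigma(F_1)$ has divisor $3R_1+R_3$, and the Wronski map is finite \cite{EH1}. So the curves with given $R_1,R_3$ form finitely many $G$-orbits. Both assertions follow.
\end{proof}

Let $\Omega_{ij}$ be the Casimir tensor acting in the factors $i$ and $j$ of \eqref{eq-V}. For distinct $z_1,\dots,z_r\in\C$ the Gaudin Hamiltonians
\[H_i(z)=\sum_{j\ne i}\frac{\Omega_{ij}}{z_i-z_j}\]
are commuting operators on $\VV$. Let $\mathcal S(z)$ be the set of $4$-dimensional spaces of polynomials of degree at most $d_1$, self-dual if $n=3$, whose vanishing orders at each $z_i$ are
\[(0,2,3,5),\qquad(0,1,2,4)\qquad\text{or}\qquad(0,2,3,4),\]
according as the $i$-th factor is $\C^5$, $\C^4$ or $\C^{4*}$. These orders account for all $4(d_1-3)$ zeros of the Wronskian. Hence $\mathcal S(z)$ is the set of $G$-orbits in $\cN$ for which $R_1$ and $R_3$ consist of the corresponding simple points $z_i$.

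We need the following special case of \cite[Theorem 3.2 and Section 4]{LMV}, which rests on \cite{MTV,Ry}.

\begin{theorem}[\cite{MTV,Ry,LMV}]\label{thm-bethe}
There are a commutative algebra $\mathcal B(z)\subset\mathrm{End}\,\VV$ containing the $H_i(z)$, and a monic fourth order differential operator in a variable $x$, whose coefficients lie in $\mathcal B(z)$ and are rational in $(x,z)$, with the following property. On each joint eigenvector of $\mathcal B(z)$ the operator induces a scalar differential operator. Taking its kernel defines a bijection from the joint eigenvalues of $\mathcal B(z)$ onto $\mathcal S(z)$.
\end{theorem}

Here $\mathcal B(z)$ is the Bethe algebra, and for $\mathfrak{so}_5$ the operator is conjugated by a power of $\prod(x-z_i)$ as in \cite{LMV}. The remaining ingredient is proved in the next subsection.

\begin{lemma}\label{lem-mono}
We have $\VV=0$ exactly when $n=3$ and $r\in\{1,3\}$. In all other cases the $H_i(z)$ have simple joint spectrum on a nonempty Zariski open set $U\subset\C^r$, and the covering $\tilde U\to U$ formed by their joint eigenlines is connected.
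\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm-null}]
For $z\in U$ the eigenlines of the $H_i(z)$ are those of $\mathcal B(z)$. So Theorem \ref{thm-bethe} gives (3). By Lemma \ref{lem-dim}, $\cN$ is empty exactly when $\VV=0$, and otherwise it has the stated dimension.

In the latter case $\tilde U$ is smooth and connected, hence irreducible. After shrinking $U$, the union of the $\mathcal S(z)$, $z\in U$, is the image of $\tilde U$ under a regular map. Its closure $\mathcal S$ is irreducible of dimension $r$. By Lemma \ref{lem-dim}, $\sigma$ maps each component of $\cN$ onto a dense constructible subset of $\mathcal S$. The components are $G$-invariant and the fibres of $\sigma$ are $G$-orbits. So any two components share a dense subset, and they coincide.
\end{proof}

\subsection{Proof of Lemma \ref{lem-mono}}
The cases $r\le1$ are trivial, so let $r\geq2$. Tensoring an irreducible module with one of our factors is multiplicity free. So $\VV$ has a basis indexed by \emph{paths} of highest weights $\nu^0,\nu^1,\dots,\nu^r$, starting and ending at the trivial module. Here $\nu^i$ is the type of the first $i$ factors. This basis diagonalizes the operators $J_i=\sum_{j<i}\Omega_{ij}$. Their eigenvalues are differences of Casimir eigenvalues and are listed below. They distinguish the steps from any given weight, so the joint spectrum of the $J_i$ is simple.

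The eigenlines of the $H_i(z)$ are unchanged by affine changes of $z$. Set $z_1=0$ and use the coordinates $t_i=z_i/z_{i+1}$, $2\le i<r$. As $\sum H_i=0$, we may replace the Hamiltonians by
\[K_i=z_iH_i=\sum_{j<i}\frac{\Omega_{ij}}{1-z_j/z_i}-\sum_{j>i}\frac{(z_i/z_j)\,\Omega_{ij}}{1-z_i/z_j},\qquad2\le i\le r .\]
These are regular at $t=0$, where $K_i=J_i$. So the eigenlines form a covering of a Zariski open neighbourhood of $0\in\C^{r-2}$, and its fibre over $0$ is the set of paths. Removing a proper subvariety does not affect connectedness. Call two paths \emph{equivalent} if they lie in the same component of this covering. We have to show that all paths are equivalent.

On the $t_i$-axis, with $u=-t_i/(1-t_i)$, we have
\[K_i=J_i+u\Omega_{i,i+1},\qquad K_i+K_{i+1}=J_i+J_{i+1},\qquad K_j=J_j\ \ (j\neq i,i+1).\]
A \emph{block} is the span of all paths with prescribed $\nu^j$ for $j\ne i$. It is invariant under these operators, and all of them except $K_i$ are scalar on it. Put $\chi(\xi,u)=\det(\xi-J_i-u\Omega_{i,i+1})$, computed on the block. An irreducible curve stays connected when finitely many points are removed. Therefore \emph{two paths of a block are equivalent if their $J_i$-eigenvalues are roots, at $u=0$, of the same irreducible factor of $\chi$.}

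Let $\sP$ be the transposition of the factors $i$ and $i+1$. Let $\sE$ be their contraction followed by insertion of the invariant tensor. Up to scaling and adding scalars, $\Omega_{i,i+1}$ is $\sP-\sE$ for $\mathfrak{so}_5$. For $\mathfrak{sl}_4$ it is $\sP$ on equal factors and $-\sE$ on dual factors. We use two kinds of blocks.

\emph{Exchange blocks.} Suppose that the two factors are equal, and that the block has dimension two, with $\Omega_{i,i+1}=\sP$, $J_i=\mathrm{diag}(c,c')$ and $J_{i+1}=\mathrm{diag}(c',c)$. The identity
\begin{equation}\label{eq-JM}
J_{i+1}=\sP J_i\sP+\Omega_{i,i+1}
\end{equation}
gives $\sP_{11}=-\sP_{22}=1/(c'-c)$. Since $\sP^2=1$, the discriminant of $\chi$ is $4u^2-4u+(c-c')^2$. So $\chi$ is irreducible if $|c-c'|\ne1$.

\emph{Return blocks.} Suppose that the two factors are dual, say $S$ and $S^*$, and that $\nu^{i-1}=\nu^{i+1}=\nu$. Write $S_\nu$ for the irreducible module. The block is the space of equivariant endomorphisms of $S_\nu\otimes S$. Its paths are the projections $p_s$ onto the summands $S_{\nu+s}$, and
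\begin{equation}\label{eq-E}
\sE p_s=m_s\sum_{s'}p_{s'},\qquad m_s=\frac{\dim S_{\nu+s}}{\dim S_\nu}>0 .
\end{equation}

\subsubsection{The case $\mathfrak{sl}_4$}
By duality we may assume that $r_3-r_1=4h\ge0$. A path is a sequence of Young diagrams with at most four rows. It starts at the empty diagram, adds $r_3$ boxes, and then removes $r_1$ boxes to end at $(h,h,h,h)$. Such paths exist. Adding a box of content $c$ has eigenvalue $c$, and removing it has eigenvalue $-c-4$.

If two boxes can be added, or removed, in either order, their contents differ by at least $2$. So the two orders are equivalent. Any two standard tableaux of the same straight or skew shape are related by such exchanges. Hence all paths with the same largest diagram $\nu^{r_3}$ are equivalent.

If $r_1>0$, consider the return blocks with $i=r_3$. Denote the eigenvalues of $J_i$ by $c_s$. By \eqref{eq-E},
\[\chi=\prod_s(\xi-c_s)+u\sum_sm_s\prod_{s'\ne s}(\xi-c_{s'}).\]
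This is linear in $u$ with coprime coefficients, so it is irreducible. Thus any corner of $\nu^{r_3}$ outside $(h,h,h,h)$ may be moved to the first row: arrange that it is added last and removed first, and use the return block. In this way we reach $\nu^{r_3}=(h+r_1,h,h,h)$. So all paths are equivalent.

\subsubsection{The case $\mathfrak{so}_5$}
The weights are pairs of integers $\nu=(\nu_1,\nu_2)$ with $\nu_1\ge\nu_2\ge0$. We call $\nu_2$ the \emph{height}. The steps $s$ from $\nu$, and the eigenvalues $\beta_s$ of $\beta=J_i+2$, are
\[\begin{array}{c|ccccc}
s&a=(1,0)&b=(0,1)&o=(0,0)&\bar b=(0,-1)&\bar a=(-1,0)\\ \hline
\beta_s&\nu_1+2&\nu_2+1&0&-\nu_2&-\nu_1-1
\end{array}\]
A step is allowed if it ends at a dominant weight, except that $o$ requires $\nu_2>0$. From $\nu\ne0$ there are three allowed steps if $\nu_2=0$ or $\nu_1=\nu_2$, and five otherwise. The numbers $\beta_s^2$ of the allowed steps are distinct. Put $\bar o=o$ and $\bar{\bar s}=s$. We establish two rules.
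\begin{itemize}
\item[(S)] Exchanging two consecutive steps with nonzero sum gives an equivalent path, provided that it gives a path.
\item[(T)] A loop $s\bar s$ based at $\nu\ne0$ is equivalent to at least one other loop $s'\bar{s}'$. If $\nu_2=0$ or $\nu_1=\nu_2$, all three loops are equivalent.
\end{itemize}

In (S) we have $\sE=0$ on the block. If the two steps are distinct, neither changes the value of $\beta$ on the other, so this is an exchange block. The two values differ by $1$ only in the following cases: $\{a,b\}$ or $\{\bar a,\bar b\}$ at $\nu_1=\nu_2$; $\{b,o\}$ at $\nu_2=0$; $\{o,\bar b\}$ at $\nu_2=1$; and $\{o,\bar a\}$ at $\nu=0$. In none of these are both orders allowed. This proves (S).

For (T) it suffices to show that $\chi$ has no linear factor on the return block. There $J_{i+1}+2=-\beta$, so \eqref{eq-JM} gives $\sP\beta+\beta\sP=\sE-1$ (compare \cite{Na}). Hence
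\[(\beta+u\sP)^2=\beta^2+u\sE-u+u^2 .\]
Let $(\beta+u\sP-u\sE)v=\xi v$ and put $q=\xi^2-u^2+u$. Applying $\beta+u\sP$ and using $\sP\sE=\sE$, we find
\begin{equation}\label{eq-eig}
(\beta^2-q)v=u(\xi+u-1+\beta)\sE v .
\end{equation}

A linear factor of $\chi$ gives an eigenvalue $\xi=\beta_s+\omega u$ for all $u$. Here $\omega$ is an eigenvalue of $\sP-\sE$, so $\omega\in\{1,-1,-4\}$. Then
\[q=\beta_s^2+(2\beta_s\omega+1)u+(\omega^2-1)u^2\]
is not constant. For small $u$ the eigenvector is close to $p_s$, so $\sE v\neq0$. Equations \eqref{eq-E} and \eqref{eq-eig} now give the identity of rational functions
\[1=u\sum_{s'}m_{s'}\frac{\beta_s+\beta_{s'}-1+(\omega+1)u}{\beta_{s'}^2-q}.\]
The denominators are pairwise coprime, and for $s'\ne s$ they do not vanish at $u=0$. So for each $s'\neq s$ the denominator divides the numerator.

For $\omega=-4$ this is impossible by degrees. For $\omega=-1$ it forces $\beta_s+\beta_{s'}=1$. For $\omega=1$ it forces $(2\beta_{s'}-1)(\beta_s+\beta_{s'}+1)=0$, that is, $\beta_s+\beta_{s'}=-1$. Each of these equations holds for at most one $s'$, whereas there are at least two steps $s'\ne s$. This proves (T).

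Now take a path whose sum of heights is least in its equivalence class. A step $b$ is not followed by $\bar b$, by (T). By (S) it is not followed by $a$ or $\bar a$, and it is followed by $o$ only if it starts at height $0$. A step $b$ starting at positive height would therefore be followed by steps $b$ forever. So all heights are at most $1$, and each $b$ is followed by $o$.

No step $a$ or $\bar a$ occurs at height $1$, since the first such step could be moved past the steps $o$ until it follows $b$. The path thus consists of steps $a,\bar a$ at height $0$ and of words $bo^j\bar b$ with $j\ge1$.

By (T), replace each loop $\bar aa$ at $(1,0)$ by $a\bar a$. The path now meets $0$ only at its ends. By (S), move all the words $bo^j\bar b$ to the left until they stand, one after another, directly behind the initial $a$. The sum of heights is the same as before. At $(1,1)$, rule (T) gives
\[oo\sim\bar bb,\qquad o\bar bbo\sim oooo\sim\bar bb\bar bb,\]
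and both replacements lower the sum of heights. So there is at most one such word, and it has $j=1$.

Finally, the replacements $a\bar a\sim\bar aa$ at nonzero weights of height $0$ reduce the path to
\[a(\bar aa)^j\bar a\qquad\text{or}\qquad a\,bo\bar b\,(\bar aa)^j\bar a,\qquad j\geq0 .\]
These paths have lengths $2j+2$ and $2j+5$. So there is no path for $r=3$, and there is exactly one class for every other $r\geq2$. This proves Lemma \ref{lem-mono}.\qed

\subsection{Proof of the main theorem}\label{sec-end}
Equality of the energies and regular homotopy are clearly necessary. The orientation preserving diffeomorphisms of $S^2$ form a connected group. So by uniformization we need only consider conformal immersions of $\CP^1$. We may also apply M\"obius transformations in the identity component.

The holomorphic immersions $\CP^1\to\CP^3$ of degree $d$ form a Zariski open subset of a projective space, and this subset contains plane curves for every $d\ge1$. By \eqref{eq-model} and Corollary \ref{cor-path}, we obtain:
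\begin{itemize}
\item[$(\dagger)$] For $n\ge4$, the twistor spheres coming from curves of degree $d$ in $Z^+$ are all Willmore homotopic, and they include compactified plane curves of energy $4\pi d$. The same holds for $Z^-$.
\end{itemize}

\emph{The case $n\ge5$.} A rotation of $S^n$ induces a reflection of $S^4$ and so interchanges $Z^+$ and $Z^-$. The assertion now follows from Theorem \ref{thm-uniton} and $(\dagger)$.

For $n=3,4$, let $\cN$ be one of the nonempty varieties of Theorem \ref{thm-null}. The curves transverse to $p_\infty^\perp$ form a Zariski open subset of $\cN$. It is nonempty, because a generic $G$-translate of any curve is transverse, and it is connected, because $\cN$ is irreducible. So the corresponding surfaces $\mathrm{Re}\,\gamma$ are all Willmore homotopic.

\emph{The case $n=3$.} By Theorem \ref{thm-old} and Section \ref{sec-34}, a Willmore two-sphere is round or comes from some $\cN^3_d$ with $d\geq4$. The round spheres form one orbit of the connected M\"obius group. So Theorem \ref{thm-null}(1) gives the assertion.

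\emph{The case $n=4$.} We first show that $\mathrm{Re}\,\gamma$ has $|e|=2|k|$, whether $\gamma$ is planar or not. Let $T\subset\C^6$ be the rank two bundle of tangent lines of $\gamma$. It is nowhere contained in $p_\infty^\perp$. The line $T\cap p_\infty^\perp$ projects onto a line $\mathcal G\subset p_\infty^\perp/p_\infty=\C^4$, the extended Gauss map of the minimal surface, and $T^\perp/T\cong\mathcal G^\perp/\mathcal G$.

All mean curvature spheres of a minimal surface pass through infinity, so $V^\perp\subset p_\infty^\perp$. Hence $V^\perp$ projects isometrically onto $(\mathcal G\oplus\bar{\mathcal G})^\perp$, and by continuity this includes the ends. So $T^\perp/T$ is the complexified normal bundle. In the Klein model $T=F_1\wedge F_3$, and $\Lambda^2F_3/T\cong\Lambda^2(F_3/F_1)$ is an isotropic line subbundle of $T^\perp/T$ of degree $d_1-d_3=2k$. Therefore $|e|=2|k|$.

A planar null curve lies in an affine isotropic plane of $\C^4$, so its real part is a compactified plane curve. Conversely, every compactified rational plane curve arises in this way. By Theorem \ref{thm-old}, $(\dagger)$ and Theorem \ref{thm-null}(2), the Willmore two-spheres of energy $4\pi d$ therefore fall into the following nonempty connected families:
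\begin{itemize}
\item the two twistor families, with $|e|=2(d-1)$;
\item one family for each $k$ with $2|k|\le d-4$, with $|e|=2|k|$.
\end{itemize}
A reflection of $S^4$ fixing $[p_\infty]$ changes the sign of $e$. It interchanges $Z^+$ and $Z^-$, and it replaces $k$ by $-k$. For $d=1$ both twistor families consist of the round spheres and coincide. In all other cases distinct families of the same energy have distinct values of $e$, and these values are the ones listed in (2). This completes the proof of Theorem \ref{thm-main}.\qed

\end{document}
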